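\documentclass[oneside,10pt]{amsart}
\usepackage[a4paper,width=160mm,top=27mm,bottom=27mm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\lsm}{\preccurlyeq}
\DeclareMathOperator{\re}{Re}
\numberwithin{equation}{section}

\begin{document}
\title[Small data blowup for the defocusing NLS on tori]{Blowup from small data for the defocusing energy-supercritical Schr\"odinger equations on generic flat tori}
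\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the defocusing Schr\"odinger equation with nonlinearity $|u|^{2q}u$, for any integer $q\geq3$, on flat tori of large dimension $d$. For a Baire generic flat metric, we construct smooth data that are arbitrarily small in $H^{3d/5}$ and whose solutions blow up in finite time. Hence global regularity on compact manifolds fails even for data that are small in a subcritical norm. The proof also gives defocusing solutions on Euclidean spaces that scatter in the past and blow up in the future.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Context}
This paper deals with the defocusing nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{NLS}
i\partial_tu+\Delta u=f(u):=|u|^{2q}u,\qquad u|_{t=0}=u_0,
\end{equation}
on a compact Riemannian manifold of dimension $d$, where $q$ is a positive integer. The scaling exponent is
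\[
s_{q,d}=\frac d2-\frac1q .
\]
The mass and the energy control the $H^1$ norm, which does not suffice to iterate the local theory when $s_{q,d}>1$.

On $\R^d$ this is a large data difficulty, because solutions that are small in the critical norm disperse and are global \cite{CW90}. On a compact manifold nothing disperses, and global regularity is in question \emph{even for small data}, as stressed for instance by Wang \cite{Wa10}. We show that the answer is negative.

\subsection{Background and earlier results}
\subsubsection{Local wellposedness}
The equation is locally wellposed in $H^s$ for $s>\frac d2-\frac1{2q}$ on any closed manifold \cite{BGT}. For the powers considered here, this improves to $s>s_{q,d}$ on flat tori \cite{Bo93,BD}.

\subsubsection{Global regularity}
Global regularity was long expected in the defocusing case \cite{Bo00}. Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS} disproved it on $\R^d$ for certain powers and $d=5,6,8,9$, and their scenario was realized on $\T^8$ in \cite{CGSS}. Blowup at the self-similar rate was obtained recently, with computer assistance, by Buck, Carballeira, G\'omez-Serrano and Shi \cite{BCGS} for certain powers and $d=3,4,5$. The preprint \cite{OAI} gives an open set of such data on $\T^{12}$, for some large powers. In all these works the datum is already close to a blowup profile. None of them provides small data in a critical or subcritical space.

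In the opposite direction, Sy \cite{Sy} on tori, and Gueye, Longmou-Moffo and Sy \cite{GLS} on general compact manifolds and for $s\le\frac d2$, constructed invariant measures together with sets $\Sigma\subset H^s$ of full measure on which the flow is global. Small quasi-periodic solutions were built in \cite{Wa16}.

\subsubsection{Long-time behavior}
Small solutions on tori may transfer energy to high frequencies \cite{CKSTT,GHP}, and unbounded Sobolev orbits on $\T^2$ are constructed in \cite{Ch}. These results do not produce singularities. On the other hand, normal forms give very long lifespans for small data of very high regularity, in the presence of external parameters or for most data; see \cite{BFM,BC}.

\subsection{Problematic and exposition of the main result}
The almost sure results leave open whether the exceptional set is really needed near the origin. We identify a flat metric on $\T^d=(\R/2\pi\Z)^d$ with the positive definite quadratic form $Q$ such that $\Delta_Qe^{in\cdot x}=-Q(n)e^{in\cdot x}$.

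\begin{theorem}\label{main}
Let $q\geq3$ be an integer and let $d\geq d_0(q)$. There is a dense $G_\delta$ set of flat metrics on $\T^d$ with the following property. For all $\eps>0$ there are $u_0\in C^\infty(\T^d)$ and $T_*<\infty$ such that:
\begin{enumerate}
\item $\|u_0\|_{H^{3d/5}}<\eps$;
\item the solution of \eqref{NLS} is smooth on $[0,T_*)$, and $\|u(t)\|_{L^\infty}\approx(T_*-t)^{-\frac1{2q}}$ as $t\uparrow T_*$;
\item $\|u(t)\|_{H^s}\to\infty$ as $t\uparrow T_*$, for every $s\geq s_{q,d}$;
\item $T_*\leq\|u_0\|_{H^{3d/5}}^{-70q}$.
\end{enumerate}
\end{theorem}

One ingredient has independent interest.

\begin{theorem}\label{euclid}
Let $q\geq2$ be an integer and let $m\geq m_0(q)$. There is a solution $W\in C^\infty((-\infty,0);\cS(\R^m))$ of \eqref{NLS} such that $e^{-it\Delta}W(t)$ converges in $\cS(\R^m)$ as $t\to-\infty$, and $\|W(t)\|_{L^\infty}\approx|t|^{-\frac1{2q}}$ as $t\uparrow0$.
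\end{theorem}

\begin{remark}
Theorem \ref{main} covers the whole singular range $s_{q,d}<s\le\frac d2$, as well as classical regularities up to $\frac d2+\frac d{10}$. In particular, on these tori the ensembles $\Sigma$ of \cite{GLS} cannot be enlarged so as to contain a neighborhood of the origin. We make no claim about the square torus, the powers $q=1,2$, smallness in every $H^s$, or the stability of our solutions. The dimension $d_0(q)$ is not computed.
\end{remark}

\begin{remark}
The datum is the sum of a trigonometric polynomial $U$, the \emph{pump}, and of a much smaller \emph{signal}. Both have frequencies $O(L)$. The modes of $U$ are chosen so that $U$ is stable, while the potential $|U|^{2q}$ acts on the signal as a lens and compresses it to a scale close to $L^{-2}$. The signal stays linear meanwhile, since the metric is irrational and it does not refocus. It then focuses once and follows the solution of Theorem \ref{euclid}. The compression gains a power of $L$ proportional to $d$, whereas the number of modes of $U$ is a power of $L$ independent of $d$.

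Several tools are borrowed. Inner equations at complex singular points go back to \cite{SK}. Solving backward from the singular time, with flat interactions, follows \cite{Me,BW}. Global existence through a quadratic phase is from \cite{CW92}, and geometric optics in the Wiener algebra is as in \cite{CDS}. Designed resonant sets appear in \cite{CKSTT}, generic sets of modes in \cite{PP,Wa16}, and growth driven by a potential in \cite{Bo99}. Euclidean windows on tori are used in \cite{IP}, and long-time Strichartz estimates by averaging over the metric are due to \cite{DGG}.
\end{remark}

\subsection{Organization of the paper}
In Section \ref{S2} we construct self-similar solutions in large dimension, without computer assistance. Theorem \ref{euclid} is proved in Section \ref{S3}. Section \ref{S4} describes the pump and its resonances, and Section \ref{S5} the long-time dynamics near it. The proof of Theorem \ref{main} is completed in Section \ref{S6}.

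\subsection{General notations}
We set $\gamma=\frac1{2q}$. The letter $\chi$ denotes a smooth cutoff with values in $[0,1]$, equal to $1$ on $\{|x|\le1\}$ and supported in $\{|x|<2\}$. We write $A\lesssim B$ for $A\le CB$, and $A\approx B$ if also $B\lesssim A$. The symbol $O(h^\infty)$ means $O(h^j)$ for every $j$. The \emph{residual} of a function $u$ is $i\partial_tu+\Delta u-f(u)$. Auxiliary letters are local to each section, except that Sections \ref{S4}--\ref{S6} share their parameters.

\section{Self-similar solutions in large dimension}\label{S2}

\begin{proposition}\label{selfsim}
Let $q\geq2$ and $m\geq m_0(q)$. There is a smooth solution $S$ of \eqref{NLS} on $((-\infty,0]\times\R^m)\setminus\{(0,0)\}$ such that, for some $A>0$,
\[
|S(t,0)|=A|t|^{-\gamma},\qquad|\partial_x^\beta S(t,x)|\lesssim_\beta(|t|+|x|^2)^{-\gamma-|\beta|/2}.
\]
\end{proposition}

Put $\eps=2/m$ and $\gamma_\omega=\gamma+i\omega$ with $\omega\in\R$. We look for
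\begin{equation}\label{ansatz}
S=A|t|^{-\gamma_\omega}(1+iz)^{-\gamma_\omega}p(z),\qquad z=\frac{|x|^2}{2m|t|},\qquad p(0)=1.
\end{equation}
With $p^*(z)=\overline{p(\bar z)}$, the equation becomes
\begin{equation}\label{outer}
\eps zp''+(1+iz)p'=\mathcal R[p]:=\eps z\Big(\frac{2i\gamma_\omega p'}{1+iz}+\frac{\gamma_\omega(\gamma_\omega+1)p}{(1+iz)^2}\Big)+\frac{A^{2q}p^{q+1}(p^*)^q}{(1+iz)^{q\gamma_\omega}(1-iz)^{q\bar\gamma_\omega}}.
\end{equation}
We need a solution that is bounded in a sector around $\R_+$. The obstruction is located at the turning point $z=i$. In the variable $\zeta=(z-i)/\sqrt\eps$ it is described by
\begin{equation}\label{inner}
p''+\zeta p'=\mathcal R_0[p]:=\frac{2\gamma p'}\zeta-\frac{\gamma(\gamma+1)p}{\zeta^2}+\kappa\zeta^{-1/2}p^{q+1}.
\end{equation}
For $w=\zeta^{-\gamma}p$, this reads $w''+\zeta w'+\gamma w=\kappa w^{q+1}$.

\subsection{The inner equation}
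\begin{lemma}\label{innerlem}
For some $\kappa=\kappa_*\in\C\setminus\{0\}$, equation \eqref{inner} has a holomorphic solution $p_*$ on a half-plane $\re\zeta>c_0$, with $|p_*-1|+|\zeta p_*'|\lesssim|\zeta|^{-1/2}$.
\end{lemma}

\begin{proof}
For $\lambda\in\C$, consider on $\mu>0$ the convolution equation
\begin{equation}\label{borel}
(\mu h)'-(\gamma+\mu^2)h=\lambda h^{*(q+1)},\qquad h=\mu^{\gamma-1}e^{\mu^2/2}b,\qquad b(0)=1.
\end{equation}
It is equivalent to
\begin{equation}\label{beq}
b'(\nu)=\lambda\nu^{-\gamma}\int_{\mu_0+\dots+\mu_q=\nu}e^{-\sum_{j<l}\mu_j\mu_l}\prod_j\mu_j^{\gamma-1}b(\mu_j).
\end{equation}
In the estimates we may assume by symmetry that $\mu_0$ is the largest variable.

\emph{Step 1: an entire function.} If $|b|\le2e^{c\mu}$, the right side of \eqref{beq} is $O(|\lambda|\nu^{-1/2}e^{c\nu})$, and its primitive is $O(|\lambda|c^{-1/2}e^{c\nu})$. With $c=C(1+|\lambda|)^2$, a contraction gives a unique solution. It is entire in $\lambda$ and satisfies $|b|\le2e^{c\mu}$. For $\nu\geq\nu_0:=2(q+1)c$ and $j\geq1$ we have $e^{-\mu_0\mu_j}|b(\mu_j)|\le2e^{-\nu\mu_j/(2q+2)}$, hence
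\[
|b'(\nu)|\lesssim|\lambda|\nu^{-3/2}\sup_{[0,\nu]}|b|.
\]
By Gronwall's lemma, $\sup|b|\lesssim e^{c\nu_0}$. So $b(\mu)$ converges as $\mu\to\infty$, locally uniformly in $\lambda$, to an entire function $F(\lambda)$ of order at most $4$, with $F(0)=1$.

\emph{Step 2: the order is exactly $4$.} The Taylor coefficients in $\lambda$ of $b$ and $b'$ are nonnegative. Those of $h$ decrease if the term $\mu^2h$ is removed from \eqref{borel}. The solution of the resulting equation has the Laplace transform $(\Gamma(\gamma)^{-q}\zeta^{1/2}-2q\lambda)^{-1/q}$. Expanding it, we see that the coefficients of $F$ satisfy, for some $c_1>0$ and all $\mu>0$,
\[
F_j\geq c_1^{j+1}e^{-\mu^2/2}\mu^{j/2}/\Gamma(\gamma+j/2).
\]
Taking $\mu=\sqrt j$ gives $F_j\geq c_2^jj^{-j/4}$, which proves the claim.

\emph{Step 3: $F$ has a zero.} Suppose not. By Hadamard's theorem $F=e^P$ with $P$ a real polynomial of degree $4$. Its leading coefficient is positive because $|F(\lambda)|\le F(|\lambda|)$. Thus $F(\lambda)\to+\infty$ as $\lambda\to-\infty$. Now the set of $\lambda\le0$ such that $\inf b>0$ is relatively open and contains $0$. It is also closed: at a limit point $b$ is nonnegative, hence nonincreasing, and so $\inf b=F(\lambda)\ne0$. This set is therefore $(-\infty,0]$. But $F\le1$ on it, a contradiction.

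\emph{Step 4: exponential bound.} Fix a zero $\lambda$ of $F$, and let $B=\sup|b|$. For $C_1$ large and $R\geq0$ put
\[
\phi_R(\mu)=\max(C_1\mu,\mu^2/2-R),\qquad X(R)=\sup_\mu|b(\mu)|e^{\mu^2/2-\phi_R(\mu)}.
\]
Then $X$ is continuous, $X(0)\le B$, and the supremum over $\mu\le2C_1$ is at most $B$. If $\phi_R(\mu_0)=C_1\mu_0$, then $\sum\phi_R(\mu_j)=C_1\nu$. Otherwise $\mu_0\geq2C_1$, so $\phi_R(\mu_j)\le\mu_0\mu_j/2$ and
\[
\sum\phi_R(\mu_j)\le\nu^2/2-R-\nu(\nu-\mu_0)/2 .
\]
It follows that
\[
|b'(\nu)|\lesssim X(R)^{q+1}\big(\nu^{-1/2}e^{C_1\nu-\nu^2/2}+\nu^{-3/2}e^{-R}\big).
\]
Integrating from $\mu\geq2C_1$ to $\infty$, we find $X\le\max(B,CC_1^{-1/2}X^{q+1})$. By continuity $X(R)\le B$ for all $R$. Hence $|h|\le B\mu^{\gamma-1}e^{C_1\mu}$.

Let $w$ be the Laplace transform of $h/\Gamma(\gamma)$. Then $p_*=\zeta^\gamma w$ solves \eqref{inner} with $\kappa_*=-\lambda\Gamma(\gamma)^q$. By \eqref{borel}, the function $h_1=h-\mu^{\gamma-1}$ satisfies $|h_1|+\mu|h_1'|\lesssim\mu^{\gamma-1/2}e^{C\mu}$. Split its Laplace integral at $\mu=1/|\zeta|$ and integrate by parts in the outer part. As $\gamma<\frac12$, this gives $|p_*-1|\lesssim|\zeta|^{-1/2}$. Cauchy's estimates on unit discs give the same bound for $p_*'$ and $p_*''$, and then \eqref{inner} gives it for $\zeta p_*'$.
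\end{proof}

\subsection{The outer equation}
Let $c$ be large, and let $\eps$ be small depending on $c$. The constants below are independent of both. Define $\theta\in(0,\frac\pi2)$ by $\cos\theta=c\sqrt\eps$, and set $D=\{|\arg z|<\theta\}$, $r_0=1/\sin\theta$ and $z_c=i+(c-1)\sqrt\eps$. On $D$ we have $|z\pm i|\geq c\sqrt\eps$ and $|z-z_c|\geq\sqrt\eps$. Put
\[
\rho=\eps^{1/4}(1+z^2)^{-1/2},\qquad\phi=\rho\exp\big(-i\eps^{-1}\cos\theta\,(e^{-i\theta}z-r_0)\big).
\]
For $R$ holomorphic on $D$, let $\|R\|=\sup_D|R/\rho|$. Note that $\|\phi\|\le1$.

\begin{lemma}\label{linear}
There is a linear map $R\mapsto(\beta,g)$, with $\beta\in\C$ and $g$ holomorphic on $D$, such that
\[
\eps zg'+(1+iz)g=R-\beta\phi,\qquad|\beta|+\|(z-z_c)g\|\lesssim\|R\|.
\]
\end{lemma}

\begin{proof}
Let $E=z^{1/\eps}e^{iz/\eps}$ and $\Lambda(R)=\int_0^{\infty e^{i\theta}}ER\,dz/z$. On this ray $|\phi|=|\rho|$, the argument of $E\phi/\rho$ is constant, and $\arg\rho\in(-\frac\pi2,0)$. Thus $\beta=\Lambda(R)/\Lambda(\phi)$ satisfies $|\beta|\le\sqrt2\|R\|$. Set
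\[
g(z)=\frac1{E(z)}\int_0^zE\,(R-\beta\phi)\frac{dz'}{\eps z'}.
\]
On the rays $z=re^{\pm i\theta}$ we have $|E|=\exp(\eps^{-1}(\log r\mp r\sin\theta))$. Along them, $|\rho|$ changes between $r$ and $r'$ by at most a factor $C(1+|r-r'|/\sqrt\eps)$.

On the lower ray the exponent has derivative $\approx(1+r)/(\eps r)$, so $|g|\lesssim\|R\||\rho|/(1+r)$. On the upper ray it is concave, with a nondegenerate maximum at $r_0$. We integrate from $0$ if $r\le r_0$, and from infinity if $r\geq r_0$, as the choice of $\beta$ allows. This gives $|g|\lesssim\|R\||\rho|/(|r-r_0|+\sqrt\eps)$. So the desired bound holds on $\partial D$. Since $g$ grows at most exponentially and $2\theta<\pi$, the Phragm\'en--Lindel\"of principle extends it to $D$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{selfsim}]
For $\kappa$ in a small disc centered at $\kappa_*$, choose $A>0$ and $\omega=O(1/|\log\eps|)$, continuously in $\kappa$, so that
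\[
A^{2q}\eps^{-q\gamma_\omega/2}=i(2i)^{1/2}\kappa .
\]
Given $R$, let $p=1+\int_0^zg$ with $g$ as in Lemma \ref{linear}. Integrate along the polygonal path $0,\ \re z+1,\ z+1,\ z$. On the last segment $|z'-i|\gtrsim\max(|z-i|,|z'-z_c|)$, and $\int|z'-z_c|^{-5/4}|dz'|\lesssim\eps^{-1/8}$. We obtain
\begin{equation}\label{pbound}
|p-1|\lesssim\|R\|\Big(\Big(\frac{\sqrt\eps}{|z-i|}\Big)^{1/4}+\eps^{1/4}\Big)\lesssim c^{-1/4}\|R\|.
\end{equation}
The three terms of $\mathcal R[p]$ have norms $O(c^{-1}\|R\|)$, $O(c^{-3/2}\sup|p|)$ and $O(|\kappa|\sup|p|^{2q+1})$, with the corresponding Lipschitz bounds. Fix $C_2$ large, and then $c$ large. The map $R\mapsto\mathcal R[p]$ is a contraction of $\{\|R\|\le C_2\}$. Its fixed point solves \eqref{outer} up to a term $-\beta_\eps(\kappa)\phi$, where $\beta_\eps$ is continuous. We must find a zero of $\beta_\eps$.

As $\eps\to0$, in the variable $\zeta$, the domain tends to $\{\re\zeta>c\}$. Moreover $\rho\to\rho_0=(2i\zeta)^{-1/2}$ and $\phi\to\phi_0=\rho_0e^{-c(\zeta-c)}$. The proof of Lemma \ref{linear} applies to $i(g'+\zeta g)=R-\beta\phi_0$, with $E=e^{\zeta^2/2}$, vertical lines in place of rays, and $\zeta-c+1$ in place of $z-z_c$. Here the pair $(\beta,g)$ with $g$ bounded is unique. With $p=1-\int_\zeta^{+\infty}g$, the same contraction solves
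\begin{equation}\label{limitpb}
i(p''+\zeta p')=i\mathcal R_0[p]-\beta_0(\kappa)\phi_0\qquad\text{for }|\kappa|<2|\kappa_*|,
\end{equation}
and $\beta_0$ is holomorphic. By \eqref{pbound}, $p^*\to1$ uniformly near $z=i$. So if $\eps\to0$ and $\kappa_\eps\to\kappa$, every limit given by Montel's theorem is the unique fixed point for \eqref{limitpb}. Therefore $\beta_\eps\to\beta_0$ uniformly near $\kappa_*$.

We may take $C_2\geq\sup|\mathcal R_0[p_*]/\rho_0|$, and then $\beta_0(\kappa_*)=0$ by uniqueness. On the other hand $\beta_0(0)\neq0$. Indeed, otherwise $w''+\zeta w'+\gamma w=0$ would have a nonzero solution decaying on a vertical line. Away from $0$, its Fourier transform would be locally a multiple of $|\mu|^{\gamma-1}e^{\mu^2/2-C\mu}$. Being tempered, it would be supported at $0$, and $w$ would be a polynomial.

Thus $\kappa_*$ is an isolated zero of $\beta_0$, of positive index, and $\beta_\eps$ has a zero for all small $\eps$. The corresponding function \eqref{ansatz} solves \eqref{NLS}, and it is smooth at $x=0$ by elliptic regularity. The derivative bounds follow from Cauchy's estimates in $D$. By the equation, all time derivatives are then locally bounded for $x\ne0$, so $S$ extends smoothly to $t=0$ there.
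\end{proof}

\section{From scattering to blowup}\label{S3}
We prove Theorem \ref{euclid} as follows.
\begin{itemize}
\item We localize $S$.
\item We observe that a strong quadratic phase in $x_1$ would make this solution global backward in time.
\item We produce that phase by means of a second wave, which crosses the solution at a very high speed.
\end{itemize}

\subsection{Solving backward from the singular time}
The next lemma holds on $\R^m$, and uniformly on the tori $(\R/2\pi N\Z)^d$, $N\geq1$, with $Q$ in a compact set. We write $\|\cdot\|_j$ for the $H^j$ norm, to which we add $\|\langle x\rangle^j\cdot\|_{L^2}$ on $\R^m$.

\begin{lemma}\label{glue}
Let $\Lambda\geq1$ and $t_1\le1$. Let $\tilde u$ be smooth for $t\in[-t_1,0)$, with residual $E$. Assume that, for all $\beta$ and $j$,
\[
\|\tilde u\|_{L^\infty}\lesssim|t|^{-\gamma},\qquad\|\partial^\beta\tilde u\|_{L^\infty}\lesssim_\beta(\Lambda/|t|)^{C_\beta},\qquad\|E\|_j\lesssim_j\epsilon(|t|/\Lambda)^j.
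\]
If $\epsilon t_1$ is small, there is a solution $\tilde u+r$ on $[-t_1,0)$ with $\|r\|_j\lesssim_j\epsilon(|t|/\Lambda)^j$ for all $j$.
\end{lemma}

\begin{proof}
Solve backward from $r(t')=0$, where $t'<0$. As long as $\|r\|_{L^\infty}\le1$, the Moser inequalities give
\[
\Big|\frac d{dt}\|r\|_{H^j}\Big|\le\frac{C_j}{|t|}\|r\|_{H^j}+C_j(\Lambda/|t|)^{C_j}\|r\|_{H^{j-1}}+\|E\|_{H^j},
\]
without the middle term if $j=0$. By Gronwall's lemma and induction on $j$, $\|r\|_{H^j}=\epsilon\,O((|t|/\Lambda)^\infty)$ uniformly in $t'$. This closes the bootstrap. The weights are handled in the same way, since $\|\langle x\rangle^{j-1}\nabla r\|_{L^2}\lesssim\|r\|_j$. We let $t'\to0$ and use compactness.
\end{proof}

We call a Schwartz solution $W$ \emph{admissible} if, as $t\uparrow0$, for some $R$ and all $\beta$,
\begin{equation}\label{adm}
|t|^\gamma|W(t,0)|\to A,\qquad\|\partial^\beta W\|_{L^\infty}\lesssim|t|^{-\gamma-|\beta|/2},\qquad(1-\chi(\cdot/R))W=O(|t|^\infty)\ \text{in }\cS.
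\end{equation}
On $\{x\ne0\}$, the equation determines a formal Taylor series in $t$ from the datum $\chi S(0)$. It agrees with that of $\chi S$ outside $\{1\le|x|\le2\}$. By Borel's lemma we can add to $\chi S$ a smooth function, supported in an annulus, so that the residual vanishes to infinite order at $t=0$. Lemma \ref{glue} and a rescaling then give an admissible solution $W_0$ on $[-2,0)$.

\subsection{Proof of Theorem \ref{euclid}}
We construct an admissible solution $W$ on $(-\infty,0)$ such that
\begin{equation}\label{scat}
e^{-it\Delta}W(t)=\varphi+O(|t|^{1-qm})\quad\text{in }\cS(\R^m),\qquad t\to-\infty.
\end{equation}

\emph{Step 1: the functional setting.} Write $x=(x_1,\tilde x)$, and let $\hat u$ be the Fourier transform in $\tilde x$. Set $J_t=x_1+2it\partial_1$ and
\[
\|u\|_{X_t}=\int_{\R^{m-1}}\big(\|\hat u\|_{L^2(\R)}+\|\partial_1\hat u\|_{L^2(\R)}+\|J_t\hat u\|_{L^2(\R)}\big)d\tilde\xi .
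\]
The map $e^{it\Delta}:X_0\to X_t$ is an isometry. The norm is invariant under translations, dilations and modulations in $\tilde x$. The operator $J_t$ obeys Leibniz' rule, up to signs, on gauge invariant products, and $\|g\|_{L^\infty(\R)}^2\lesssim|t|^{-1}\|g\|_{L^2}\|J_tg\|_{L^2}$. Hence
\begin{equation}\label{prod}
\|u\|_{L^\infty}\lesssim\langle t\rangle^{-1/2}\|u\|_{X_t},\qquad\|u_1\bar u_2\cdots u_{2q+1}\|_{X_t}\lesssim\langle t\rangle^{-q}\prod\|u_j\|_{X_t}.
\end{equation}
So $e^{-it\Delta}u$ solves a locally Lipschitz ODE in $X_0$. Since $q\geq2$, we have:
\begin{itemize}
\item[($\ast$)] if $\|u(-T_1)\|_{X_{-T_1}}\le C$ and $T_1\geq T_1(C)$, then $u$ exists and is bounded in $X_t$ for $t\le-T_1$.
\end{itemize}
Call a datum \emph{dispersive} if its solution exists and is bounded in $X_t$ for all earlier times. By ($\ast$) and continuity of the flow, this property is open with respect to the datum and the initial time.

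\emph{Step 2: a quadratic phase.} Consider the datum $e^{-i\beta x_1^2/4}W_0(-1)$ at time $-1$, with $\beta>0$, and let $t_*=-1+1/\beta$. The quantity
\[
Y(t)=\int\big(\|\hat u\|_{L^2}+\beta\|J_{t-t_*}\hat u\|_{L^2}\big)d\tilde\xi
\]
is independent of $\beta$ at $t=-1$. As in \eqref{prod}, $|Y'|\lesssim(\beta|t-t_*|)^{-q}Y^{2q+1}$. The coefficient has integral $O(1/\beta)$ on $(-\infty,-1]$. So $Y$ stays bounded if $\beta$ is large, and Gronwall's lemma bounds $\partial_1u$ as well. The datum is therefore dispersive.

Define $g\in C_c^\infty(\R)$, $g\geq0$, by
\[
(q+1)g^{2q}=\beta(R^2-x_1^2/4)\chi(x_1/R)^{2q},\qquad\beta R^2\in2\pi\Z .
\]
For $R$ large, $e^{i(q+1)g^{2q}}W_0(-1)$ is close to the previous datum, hence dispersive.

\emph{Step 3: the averaged equation.} Let $\sigma=(\sigma_2,\dots,\sigma_m)$. Take $h\in C_c^\infty(\{0<\sigma_2<2\})$ with $\int_0^1|h(2se_2)|^{2q}ds=1$. For $\eta>0$, let $b(t,x_1;\sigma)$ solve the one-dimensional equation \eqref{NLS} with
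\[
b(-1,x_1;\sigma)=\eta^{-\gamma}g(x_1)h(\sigma/\eta).
\]
By the conservation of mass and energy and the pseudoconformal law, $b$, $\partial_1b$ and $J_tb$ are bounded in $L^2(\R)$ for $t\in\R$. The same holds for their $\sigma$-derivatives, by \eqref{prod} and Gronwall's lemma. Let $B(t,x_1)=b(t,x_1;-2(t+1)e_2)$. It vanishes for $t\notin[-1-\eta,-1]$.

The mean of $f(w+e^{i\vartheta}B)$ over $\vartheta$ has the form $P(|w|^2,|B|^2)w$. Here $P$ is a homogeneous polynomial with $P(s,0)=s^q$ and $P(0,s)=(q+1)s^q$. Let $w$ solve
\[
i\partial_tw+\Delta w=P(|w|^2,|B|^2)w,\qquad w=W_0\ \text{ for }t\geq-1.
\]
Put $t=-1-\eta s$ with $s\in[0,1]$, and let $\eta\to0$. The dispersion disappears from the equation of $\eta^\gamma b$, so $\eta|B|^{2q}\to g^{2q}|h(2se_2)|^{2q}$ in $H^1(\R)$. In the equation of $w$, the dispersion and all the other terms of $\eta P$ disappear. Hence $w(-1-\eta)\to e^{i(q+1)g^{2q}}W_0(-1)$ in $X_0$. We fix $\eta$ so small that $w$ is bounded in $X_t$ on $(-\infty,-\frac12]$.

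\emph{Step 4: the fast wave.} For $v$ large, set
\[
Z^0(t,x)=e^{i(vx_2-v^2t)}\,b\big(t,x_1;\tilde x/v-2(t+1)e_2\big).
\]
Its $X_t$ norm is bounded uniformly in $t$ and $v$, and its residual is $O(v^{-2})$ in $X_t$. Let $Z$ be the solution with $Z(0)=\chi(x_1/v)Z^0(0)$. On $[-\frac12,0]$ we have $Z=Z^0+o(1)$ in $X_t$. In particular $Z$ is uniformly bounded, and its Schwartz seminorms grow polynomially in $v$.

The datum $Z(0)$ is compactly supported in $\{x_2\geq2v\}$, and $Z$ vanishes to infinite order at $t=0$ outside this support. Energy estimates with the weights $(2v+2vt-x_2)_+^j$, performed in the moving frame, show that $Z$ and its derivatives are $O(v^{-\infty})$ on $\{x_2\le v/2\}$. By interpolation they are $O((|t|/v)^\infty)$ there. On $\{x_2\geq v/2\}$ the same is true of $W_0$, by \eqref{adm}. So the residual $f(W_0)+f(Z)-f(W_0+Z)$ of $W_0+Z$ is $O((|t|/v)^\infty)$ in $\cS$. Lemma \ref{glue}, with $\Lambda=1/\epsilon=v$, gives an admissible solution $W$ on $[-\frac12,0)$ such that $W=w+Z^0+o(1)$ at $t=-\frac12$.

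\emph{Step 5: averaging.} Fix $T_1$ and consider the residual of $w+Z^0$ on $[-T_1,-\frac12]$. Each monomial of $f(w+Z^0)-f(Z^0)$ contains a factor $w$ or $\bar w$. In it, $\tilde x/v$ may therefore be replaced by $0$ with an error $o(1)$ in $X_t$, since on the Fourier side this is an approximation of the identity. Up to $o(1)$, the residual is thus a finite sum
\[
\sum_{n\ne0}e^{in(vx_2-v^2t)}F_n(t),
\]
with $F_n$ continuous in $X_0$ and independent of $v$. In Duhamel's formula, $\hat F_n(t,\cdot,\tilde\xi)$ is multiplied by $\exp(it(2nv\xi_2+(n^2-n)v^2))$. By the Riemann--Lebesgue lemma and dominated convergence in $\tilde\xi$, these integrals tend to $0$ in $X_0$, uniformly in their endpoints.

Gronwall's lemma gives $W=w+Z^0+o(1)$ on $[-T_1,-\frac12]$. The bound on $w+Z^0$ does not depend on $T_1$. So ($\ast$) applies if we fix first $T_1$ and then $v$ large.

Finally, $\|W\|_{L^\infty}^{2q}$ is integrable at $-\infty$. By the Moser inequalities, $\partial^\beta W$ and $(x+2it\nabla)^\beta W$ are bounded in $L^2$ for $t\le-1$ and all $\beta$. Then $\|\partial^\beta W\|_{L^\infty}\lesssim|t|^{-m/2}$, and Duhamel's formula gives \eqref{scat}.\qed

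\section{The pump and its resonances}\label{S4}
From now on $q\geq3$. We fix $\delta>0$ small depending on $q$, and set
\[
\kappa=\lceil1/\delta\rceil\geq q,\qquad b=\kappa^2,\qquad k=2q(2b+1)+1.
\]
We write $d=m+d'$, with $m=\ell b$ and $(q-1)k\le d'<(q-1)k+b$. A frequency is written
\[
n=(\xi_1,\dots,\xi_\ell,\nu)\in(\Z^b)^\ell\times\Z^{d'} .
\]
We call $\xi_I$ its \emph{blocks} and $\nu$ its \emph{tag}, and we put $\sigma(n)=\sum_I\xi_I\in\Z^b$. The large parameter $L$ is a power of $2$, and $M=L^2$. Constants may depend on everything except $L$.

\subsection{A family of metrics}
Let $v_1,\dots,v_q\in\R^{q-1}$ be the unit vertices of a regular simplex centered at $0$. For $r\le q$, put $v_{q+r}=-v_r$, $\epsilon_r=1$ and $\epsilon_{q+r}=-1$. Let $\mathsf A$ be the lattice generated by the $v_r$. We use three facts.
\begin{enumerate}
\item[(A1)] The shortest nonzero vectors of $\mathsf A$ are $v_1,\dots,v_{2q}$. Indeed,
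\[
\Big|\sum_{r\le q}c_rv_r\Big|^2=\frac1{q-1}\sum_{r<r'\le q}(c_r-c_{r'})^2 .
\]
\item[(A2)] For $c\in\Z^{2q}$, the sums $\sum c_rv_r$ and $\sum c_rv_r^{\otimes2}$ both vanish if and only if $c\in\Z\epsilon$. Indeed, the $v_r^{\otimes2}$, $r\le q$, are independent because $q\geq3$.
\item[(A3)] If $v\in\mathsf A$ and $v^{\otimes2}$ is in the span of the $v_r^{\otimes2}$, then $|v|^2\neq2$. For $q=3$, the form $x^2+xy+y^2$ omits the value $2$. For $q\geq4$, a combination of two or more $v_r^{\otimes2}$ has rank at least $2$, so $v$ is a rational multiple of some $v_r$.
\end{enumerate}

Let $j:\mathsf A\to\Z$ be the homomorphism whose values $j_r=j(v_r)$ satisfy $j_1=2$, $j_2=5$, and $j_r=3^r$ for $3\le r<q$. The $2q$ numbers $j_r$ are distinct and nonzero, and
\begin{equation}\label{nodiv}
j_r-j_{r'}\ \text{ never divides }\ j_{r'}.
\end{equation}
This is clear for opposite signs, and for ratios larger than $2$. The only other case is that of the two largest absolute values. These are $5$ and $7$ if $q=3$, and $3^{q-1}$ and $(3^q-13)/2$ otherwise. They are coprime and not consecutive.

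We identify $\mathsf A\otimes\Z^k$ with a direct summand of $\Z^{d'}$, and extend $j\otimes\mathrm{id}$ by zero to a map $J:\Z^{d'}\to\Z^k$. Let $\mathcal Q$ be the vector space of the forms
\[
Q(n)=\sum_I\theta_I(\xi_I)+\theta'(\nu)+\Theta(\sigma(n),J\nu),
\]
where $\theta_I,\theta'$ are quadratic and $\Theta$ is bilinear. Set
\[
\fq(n)=\big(n,\ \xi_1^{\otimes2},\dots,\xi_\ell^{\otimes2},\ \nu^{\otimes2},\ \sigma(n)\otimes J\nu\big).
\]
An integer combination of frequencies is \emph{resonant} if the same combination of the $\fq(n)$ vanishes. This means that its momentum vanishes, and that its time frequency vanishes for every $Q\in\mathcal Q$.

\subsection{The modes}
An \emph{edge} is a triple $g=(I,\xi,e)$, where $I\le\ell$, $\xi\in\Z^b$, $|\xi|_\infty\le M$, and $e$ is a basis vector of $\Z^b$. There are $O(L^{2b})$ edges. We choose $\omega_g\in\{1,\dots,L\}^k$ so that any $2q+1$ of these vectors are independent. This can be done one edge at a time, since only $O(L^{4qb}L^{2q})=o(L^k)$ points are excluded at each step.

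\begin{lemma}\label{gadget}
For each edge $g=(I,\xi,e)$ there are nonzero vectors $\alpha_{g,1},\dots,\alpha_{g,2q}\in\Z^b$, of size $O(L)$, such that
\[
\sum\epsilon_r\alpha_{g,r}=e,\qquad\sum\epsilon_rj_r\alpha_{g,r}=0,\qquad\sum\epsilon_r\alpha_{g,r}^{\otimes2}=(\xi+e)^{\otimes2}-\xi^{\otimes2}.
\]
Vectors attached to different values of $I$ are distinct.
\end{lemma}

\begin{proof}
Let $\langle x,y\rangle=\sum\epsilon_rx_ry_r$ on $\Z^{2q}$. Let $j'$ be a homomorphism $\mathsf A\to\Z$ independent of $j$. The sequences $\mathbf1,j,j'$ are independent and span a totally isotropic subspace.

Since $3$ and $4$ are differences of the $j_r$, there is $h^0\in\Z^{2q}$ with $\langle h^0,\mathbf1\rangle=1$ and $\langle h^0,j\rangle=0$. Take $h^1\in\Z^{2q}$ orthogonal to $\mathbf1$ and $j$ but not to $j'$, and let $h=h^0+Lh^1$. Then $|\langle h,j'\rangle|\approx L$, and $\langle h,h\rangle=O(L^2)$ is odd. Euclidean division gives $y,y'\in\Z^b$ of size $O(L)$ with
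\[
y+\langle h,j'\rangle y'=\xi+\tfrac12(1-\langle h,h\rangle)e .
\]
Then $\alpha_{g,r}=y+j'_ry'+h_re+C^ILj_re_1$ satisfies the three identities. For a large integer $C$, the last term ensures the remaining properties.
\end{proof}

Let $p_{g,r}\in\Z^d$ have $I$-th block $\alpha_{g,r}$, all other blocks zero, and tag $v_r\otimes\omega_g$. Let $\cP$ be the set of these modes. Their tags are distinct, their size is $O(L)$, and $K:=\#\cP\lesssim M^b$. We put $\epsilon^g=\sum_r\epsilon_r\delta_{p_{g,r}}$. For $c:\cP\to\Z$ we write $\fq(c)=\sum c_p\fq(p)$ and $|c|=\sum|c_p|$.

\begin{proposition}\label{res}
Let $n,n'\in\Z^d$ and $c:\cP\to\Z$.
\begin{enumerate}
\item If $\sum c_p=1$, $|c|\le2q+1$ and $\fq(n)=\fq(c)$, then $n\in\cP$ and $c=\delta_n$.
\item If $\sum c_p=2$, $|c|\le2q$ and $\fq(n)+\fq(n')=\fq(c)$, then $n,n'\in\cP$ and $c=\delta_n+\delta_{n'}$.
\item If $\sum c_p=0$, $|c|\le2q$ and $\fq(n)-\fq(n')=\fq(c)$, then, for a constant $C_0$,
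\[
\max(|n|_\infty,C_0M)=\max(|n'|_\infty,C_0M).
\]
\item Up to exchanging $n$ and $n'$ and changing the sign of $c$, the solutions in (3) with $c\ne0$ and with one tag equal to zero are exactly the following. We have $c=\epsilon^g$ for an edge $g=(I,\xi,e)$, both tags vanish, and $n,n'$ differ only in their $I$-th blocks, which are $\xi+e$ and $\xi$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\nu,\nu'$ be the tags of $n,n'$. The support of $c$ involves at most $2q+1$ edges. The corresponding lattices $\mathsf A\otimes\omega_g$ form a direct sum $\Lambda$, which we declare to be an orthogonal sum of copies of $\mathsf A$. The trace of the $\nu^{\otimes2}$ component of $\fq(c)$ is then $\sum c_p$. By (A2), if $|c'|\le2q+2$, $c'$ involves only these edges, and the $\nu$ and $\nu^{\otimes2}$ components of $\fq(c')$ vanish, then
\begin{equation}\label{null}
c'=0\qquad\text{or}\qquad c'=\pm\epsilon^g .
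\end{equation}
Note also that the last component of $\fq(\epsilon^g)$ is zero.

(1) We have $\nu\in\Lambda$ and $|\nu|^2=1$. By (A1), $\nu$ is the tag of some $p\in\cP$, and \eqref{null} applies to $c'=c-\delta_p$. If $c'=\pm\epsilon^g$, then $\sigma(n)-\sigma(p)=\pm e$. The last component then gives $e\otimes J\nu=0$, which is false.

(2) Both $\nu$ and $\nu'$ lie in the range of $\nu^{\otimes2}+\nu'^{\otimes2}$, hence in the span of $\Lambda$. Let $s,s'\in\mathbb Q$ be their coordinates along one vector of a basis of $\Lambda$. Then $s+s'$ and $s^2+s'^2$ are integers of the same parity. So $ss'\in\Z$, and therefore $s,s'\in\Z$. Thus $\nu,\nu'\in\Lambda$ and $|\nu|^2+|\nu'|^2=2$. If $\nu'=0$, then $\nu^{\otimes2}$ is block diagonal, so $\nu$ lies in a single summand, contrary to (A3). Hence $\nu,\nu'$ are the tags of some $p,p'\in\cP$.

Write $n=p+\eta$ and $n'=p'+\eta'$, and apply \eqref{null} to $c'=c-\delta_p-\delta_{p'}$. In both cases
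\[
\sigma(\eta)\otimes J\nu+\sigma(\eta')\otimes J\nu'=0 .
\]
If $c'=\pm\epsilon^g$, then $\sigma(\eta)+\sigma(\eta')=\pm e$, so $J\nu'$ is an integer multiple of $J\nu-J\nu'$. This contradicts either the independence of the $\omega_g$ or \eqref{nodiv}.

So $c'=0$ and $\eta'=-\eta$. The component $\xi_I^{\otimes2}$ shows that the $I$-th block of $\eta$ is either zero or that of $p'-p$. If $p=p'$ we are done. Otherwise $J\nu\ne J\nu'$, hence $\sigma(\eta)=0$. As the $\alpha_{g,r}$ are nonzero, and distinct for distinct $I$, this forces $\eta=0$.

(3) If two corresponding blocks $\xi,\xi'$ of $n,n'$ differ, then $|\xi-\xi'||\xi+\xi'|\lesssim M$ and $1\le|\xi-\xi'|\lesssim L$. So both are $O(M)$. The same holds for the tags.

(4) If $\nu'=0$, then $\nu\in\Lambda$ and $|\nu|^2=0$. Now \eqref{null} applies to $c$, and Lemma \ref{gadget} gives the assertion.
\end{proof}

\section{Long-time dynamics near the pump}\label{S5}
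We write $X\lsm Y$ if $X\lesssim M^{C\delta d}Y$ with $C$ depending \emph{only on $q$}. We take $d$ so large that the finitely many exponents below which depend only on $q$ and $\delta$ are at most $\delta d$. For instance $K\lsm1$ and $M^{d'}\lsm1$. The smallness of $\delta$ is used to absorb the factors $M^{C\delta d}$ in strict inequalities between exponents. Set
\[
N=M^{1-\delta},\quad a=M^{-\frac{5d}{16}},\quad\tau=N^{-\frac32},\quad t_0=N^{-\frac54},\quad h_0=(q+1)(q!)^2a^{2q},\quad T=\frac1{4\tau h_0}.
\]
Then $a^{-2q}\le T\lsm a^{-2q}$. The pump is the free wave
\[
U(t,x)=\sum_{p\in\cP}z_pe^{i(p\cdot x-Q(p)t)},\qquad|z_p|=a .
\]
Its phases are chosen so that, for every edge $g=(I,\xi,e)$,
\begin{equation}\label{phases}
\prod_{r\le q}z_{p_{g,r}}\bar z_{p_{g,q+r}}=a^{2q}e^{i\tau(|\xi+e|^2-|\xi|^2)}.
\end{equation}
We denote points of $\T^d$ by $(x,y)\in\T^m\times\T^{d'}$ from now on. Let $\theta$ be the matrix of the restriction of $Q$ to $\R^m$. With $\varphi$ as in \eqref{scat}, let $\varphi_N$ be the periodization of $N^{1/q}\varphi(N\theta^{-1/2}x)$. It does not depend on $y$.

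We use the weight $\varpi(n)=\max(1,|n|_\infty/(C_0M))^d$ and the norms
\[
\|u\|_M=\|\varpi\hat u\|_{\ell^2}\approx\sum_{|\beta|\le d}M^{-|\beta|}\|\partial^\beta u\|_{L^2},\qquad\|u\|_*=\sum_{|\beta|\le d}M^{-|\beta|}\|\partial^\beta u\|_{L^\infty}.
\]
Fix a closed ball $\mathcal B\subset\mathcal Q$ consisting of positive definite forms. The symbols $\mathbb P$ and $\mathbb E$ refer to the normalized Lebesgue measure on $\mathcal B$.

\begin{proposition}\label{long}
For $Q\in\mathcal B$ outside a set of probability $O(1/M)$, the following holds. If a smooth datum at time $-t_0$ satisfies
\begin{equation}\label{match}
\|u(-t_0)-U(-t_0)-e^{-it_0\Delta_Q}\varphi_N\|_M\le M^{-\frac{11d}{16}},
\end{equation}
then the solution exists on $[-T,-t_0]$, and $\|u(-T)\|_{H^{3d/5}}\lsm M^{-d/80}$.
\end{proposition}

The proof requires an analysis of the linearized flow, of the lens, and of the dispersion.

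\subsection{The linearized flow}
By Proposition \ref{res}(1), the resonant part of $f(U)$ is supported in $\cP$. Its coefficients are $z_pF_p$, where the $F_p$ are real polynomials in the $|z_{p'}|^2$, which are deduced from one another by permutations. Since all $|z_p|$ are equal, this part is $\lambda U$, with $0\le\lambda\le\Gamma:=(Ka)^{2q}$. Note that $\Gamma\lsm M^{-15d/8}$ and $\Gamma T\lsm1$. Writing $u=e^{-i\lambda t}(U+\rho)$, we get
\begin{equation}\label{rho}
i\partial_t\rho+\Delta_Q\rho=\big((q+1)|U|^{2q}-\lambda\big)\rho+qU^{q+1}\bar U^{q-1}\bar\rho+G+\mathcal N(\rho).
\end{equation}
Here $G=f(U)-\lambda U$, and $\mathcal N$ is at least quadratic in $\rho$.

In the variable $Y=e^{-it\Delta_Q}\rho$, the linear homogeneous part of \eqref{rho} reads $Y'=\cL(t)Y$. Expanding $U$, we write $\cL-i\lambda$ as a sum of $O(K^{2q})$ operators. Each is a shift of the frequencies, or a reflection composed with conjugation, with entries $O(a^{2q})e^{it\Omega}$. The phase $\Omega$ is a linear function of $Q\in\mathcal Q$ with integer coefficients.

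Let $R=M^{2qb+3}$. We let $\cL_0$ consist of $i\lambda$, of the resonant entries, and of the entries of the shifts that connect two frequencies larger than $R$. Let $\cU$ and $\cU_0$ be the propagators of $\cL$ and $\cL_0$.

\begin{lemma}\label{prop}
Outside a set of probability $O(1/M)$, we have for $t,t'\in[-T,0]$, in the norm $\|\cdot\|_M$,
\[
\|\cU_0(t,t')\|\lsm1,\qquad\|(\cU-\cU_0)(t,t')\|\lsm M^{-\frac{11d}8},\qquad\Big\|\int_{t'}^t\cU(t,s)\,ie^{-is\Delta_Q}G(s)\,ds\Big\|_M\lsm M^{-\frac{27d}{16}}.
\]
\end{lemma}

\begin{proof}
By Proposition \ref{res}(1) and (2), $\cL_0$ preserves $\ell^2(\cP)$ and its orthogonal complement. On $\ell^2(\cP)$ it is the linearization of $iz_p'=(F_p-\lambda)z_p$ at an equilibrium. It maps variations of the moduli to variations of the phases, and it annihilates the latter. So $\cL_0^2=0$ there, and the propagator is $O(1+\Gamma T)$.

On the complement, $\cL_0$ contains no conjugation, so it is skew-adjoint on $L^2$. Its resonant part commutes with $\varpi$, by Proposition \ref{res}(3). Along its other entries $\varpi$ changes by a factor $1+O(L/R)$, and $\Gamma TL/R\lesssim1$. This proves the first bound.

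Next we count the distinct phases $\Omega$ in $G$ and $\cL-\cL_0$ that can be smaller than $1$ in absolute value.
\begin{itemize}
\item There are $O(K^{2q+1})$ phases in $G$.
\item For the reflections, $|\Omega|\le1$ forces $|n|\lesssim L$. This leaves $O(K^{2q}L^d)$ phases.
\item For a given shift, $\Omega$ depends on $n$ only through $\nu$, $\sigma(n)$ and at most $2q$ blocks. This leaves $O(K^{2q}R^{d'+(2q+1)b})$ phases.
\end{itemize}
The total is $\lsm M^{d/2}$. Each phase is a nonzero integer linear form, so $\mathbb P(|\Omega|<s)\lesssim s$. Outside a set of probability $O(1/M)$, all of them satisfy $|\Omega|^{-1}\lsm M^{d/2}$.

Consequently $\mathcal A(t)=\int_0^t(\cL-\cL_0)$ has norm $\lsm\Gamma M^{d/2}\lsm M^{-11d/8}$. If $Y'=\cL Y$, then $\tilde Y=(1-\mathcal A)Y$ solves
\[
\tilde Y'=\cL_0\tilde Y+(\cL_0\mathcal A-\mathcal A\cL)Y .
\]
Since $\|\cL\|+\|\cL_0\|\lesssim\Gamma$ and $\Gamma T\lsm1$, Duhamel's formula gives the second bound. Finally $e^{-is\Delta_Q}G$ has a primitive of size $\lsm a\Gamma M^{d/2}$, and an integration by parts gives the third.
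\end{proof}

\subsection{The lens}
Let $\Delta$ be the standard Laplacian of $\T^m$. By Proposition \ref{res}(4) and \eqref{phases}, $\cL_0$ acts on the modes with zero tag and $|n|_\infty<M$ as $-i(\lambda'+H)$. Here $\lambda'=O(\Gamma)$ is a real constant independent of $Q$, and
\[
H=2h_0\,e^{-i\tau\Delta}\Big(\sum_{l=1}^m\cos x_l\Big)e^{i\tau\Delta}.
\]
We define the signal by
\[
V(t)=e^{it\Delta_Q}Y_0(t),\qquad Y_0(t)=e^{-it(\lambda'+H)}\varphi_N .
\]

\begin{lemma}\label{lens}
For $t\in[-T,0]$ and all $\beta$,
\[
\|\partial^\beta Y_0(t)\|_{L^2}\lesssim N^{|\beta|+\frac1q-\frac m2},\qquad\|\partial^\beta Y_0(-T)\|_{L^2}\lesssim N^{\frac{|\beta|}2+\frac1q-\frac m2}.
\]
The same bounds hold for the derivatives of $Y_0$ with respect to $\theta$.
\end{lemma}

\begin{proof}
We work on $\R^m$ and periodize afterwards. We have $\tau N=N^{-1/2}$ and $\tau N^2\geq1$. So the explicit kernel of $e^{i\tau\Delta}$ gives
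\[
e^{i\tau\Delta}\varphi_N=N^{\frac1q-\frac m4}e^{i|x|^2/4\tau}\Psi(\sqrt Nx),
\]
where $\Psi$ and its $\theta$-derivatives are bounded in $\cS$. Up to a constant of modulus one, $e^{i\tau\Delta}Y_0(-sT)$ has the same form, with the phase
\[
\Phi_s(x)=\frac1{2\tau}\sum_l\Big(\frac{x_l^2}2-s(1-\cos x_l)\Big).
\]
For $s\in[0,1]$ and $\beta\neq0$ we have $|\partial^\beta\Phi_s|\lesssim N^{|\beta|}\langle\sqrt Nx\rangle$. For $s=1$ the quadratic terms cancel, and $|\partial^\beta\Phi_1|\lesssim N^{|\beta|/2}\langle\sqrt Nx\rangle^3$. The lemma follows from Leibniz' rule.
\end{proof}

In particular $\|V(t)\|_M\lsm M^{-d/2}$. The part of $Y_0$ with $|n|_\infty\geq M$ is $O(M^{-\infty})$, and so
\begin{equation}\label{Y0}
Y_0'=\cL_0Y_0+O(M^{-\infty}).
\end{equation}

\subsection{Dispersion over long times}
\begin{lemma}\label{disp}
Outside a set of probability $O(1/M)$,
\[
\Big(\int_{-T}^{-t_0}\|V\|_*^{2q}dt\Big)^{\frac1{2q}}\lsm M^{-\frac{3d}{16}},\qquad\|e^{it\Delta_Q}g\|_{L^{2q}([-T,0];L^\infty)}\lsm M^{\frac{9d}{16}}\|g\|_M\quad\text{for all }g.
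\]
\end{lemma}

\begin{proof}
We first show that, for $t\ne0$ and $g$ independent of $Q$,
\begin{equation}\label{moment}
\big(\mathbb E\|e^{it\Delta_Q}g\|_{L^\infty}^{2\kappa}\big)^{\frac1{2\kappa}}\lsm\max(1,|t|^{-d/4})\|g\|_M.
\end{equation}
Suppose that $g$ has frequencies $O(M')$, where $M'\geq M$. Majorize $\mathbf1_{\mathcal B}$ by a nonnegative Schwartz function on $\mathcal Q$ with compactly supported Fourier transform, and expand the $L^{2\kappa}$ norm. Two $\kappa$-tuples of frequencies $(n^l)$ and $(\tilde n^l)$ contribute only if, in each block,
\[
\sum_l(\tilde\xi_I^l)^{\otimes2}=\sum_l(\xi_I^l)^{\otimes2}+O(1/|t|).
\]
Then each $\tilde\xi_I^l$ lies within $O(|t|^{-1/2})$ of the span of $\xi_I^1,\dots,\xi_I^\kappa$. This leaves $O(M'^\kappa\max(1,|t|^{-b/2}))$ choices for it. By Schur's test,
\[
\big(\mathbb E\|e^{it\Delta_Q}g\|_{L^{2\kappa}}^{2\kappa}\big)^{\frac1{2\kappa}}\lesssim M'^{(\kappa\ell+d')/2}\max(1,|t|^{-m/4})\|g\|_{L^2}.
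\]
Bernstein's inequality costs a further $M'^{d/2\kappa}$. Since $\kappa\ell$, $d'$ and $d/\kappa$ are at most $\delta d$, a dyadic summation gives \eqref{moment}.

The function $Y_0(t)$ depends on $Q$ only through $\theta$. Regard this $\theta$ as an independent parameter. By the Sobolev inequality, a supremum over it is bounded by integrals of finitely many $\theta$-derivatives. We apply \eqref{moment} to these and use Lemma \ref{lens}. We get
\[
\Big(\mathbb E\int_{-T}^{-t_0}\|V\|_*^{2q}\Big)^{\frac1{2q}}\lsm\big(T^{\frac1{2q}}+t_0^{-d/4}\big)M^{-d/2}\lsm M^{-\frac{3d}{16}}.
\]

Next let $\mathcal K(t)$ be the convolution kernel of $e^{it\Delta_Q}\varpi(D)^{-2}$. Then $\|\mathcal K(t)\|_{L^\infty}\lesssim M^d$ and $\|\mathcal K(0)\|_M\lesssim M^{d/2}$. We use the first bound for $|t|\le1$, and \eqref{moment} for $|t|\geq1$. As $T\geq M^{qd/2}$,
\[
\mathbb E\int_{-T}^T\|\mathcal K\|_{L^\infty}^q\,dt\lsm M^{qd}+TM^{qd/2}\lsm TM^{qd/2}.
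\]
By the $TT^*$ argument and Young's inequality, the constant in the second estimate of the lemma is at most $C\|\mathcal K\|_{L^qL^\infty}^{1/2}$. Since $T^{1/2q}M^{d/4}\lsm M^{9d/16}$, Markov's inequality gives both claims.
\end{proof}

\begin{proof}[Proof of Proposition \ref{long}]
Take $Q$ as in Lemmas \ref{prop} and \ref{disp}. We have $\cU(t,t')=1+\int_{t'}^t\cL\,\cU$ and $\Gamma T\lsm1$. So the second estimate of Lemma \ref{disp} also holds for $e^{it\Delta_Q}\cU(t,t')g$, uniformly in $t'$.

Write $\rho=V+w$. By \eqref{match} and the smallness of $\Gamma$, $\|w(-t_0)\|_M\lesssim M^{-11d/16}$. On an interval of existence $[t,-t_0]\subset[-T,-t_0]$, let
\[
\mathcal X=\sup\|w\|_M,\qquad\mathcal Y=\|w\|_{L^{2q}L^\infty}.
\]
Apply Duhamel's formula to \eqref{rho}, with the propagator $\cU$. By Lemma \ref{prop} and \eqref{Y0}, both the contribution of $G$ and the difference between $V$ and the exact linear solution with the same datum are $\lsm M^{-27d/16}$ in $\|\cdot\|_M$. By the Sobolev inequality, they are $\lsm T^{1/2q}M^{d/2}M^{-27d/16}\lsm M^{-7d/8}$ in $L^{2q}L^\infty$. Therefore
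\begin{equation}\label{boot}
\mathcal X+M^{-\frac{9d}{16}}\mathcal Y\lsm M^{-\frac{11d}{16}}+\int\|\mathcal N\|_M\,dt.
\end{equation}
Each monomial of $\mathcal N$ has at least two factors among $V$, $w$ and their conjugates. The Moser inequalities give
\[
\|\mathcal N\|_M\lesssim\big(\|U\|_*+\|V\|_*+\|w\|_{L^\infty}\big)^{2q-1}\Big(\|V\|_*\|V\|_M+\big(\|V\|_*+\|w\|_{L^\infty}\big)\|w\|_M\Big).
\]
Moreover $\int\|U\|_*^{2q}\lesssim\Gamma T\lsm1$. As long as $\mathcal Y\le M^{-d/16}$, H\"older's inequality and Lemma \ref{disp} yield
\[
\int\|\mathcal N\|_M\,dt\lsm M^{-\frac{11d}{16}}+M^{-\frac d{16}}\mathcal X .
\]
Then \eqref{boot} gives $\mathcal X\lsm M^{-11d/16}$ and $\mathcal Y\lsm M^{-d/8}$. This closes the bootstrap, and the solution reaches the time $-T$.

Let $s=3d/5$. At time $-T$, by Lemma \ref{lens},
\[
\|U\|_{H^s}\lsm aL^s=M^{-\frac d{80}},\qquad\|V\|_{H^s}\lsm M^{\frac s2-\frac d2}=M^{-\frac d5},\qquad\|w\|_{H^s}\lsm M^{s-\frac{11d}{16}}=M^{-\frac{7d}{80}}.\qedhere
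\]
\end{proof}

\section{Proof of the main theorem}\label{S6}
\subsection{The Euclidean window}
The next statement uses no arithmetic property of the metric.

\begin{proposition}\label{short}
Let $Q$ range over a compact set of positive definite forms on $\R^d$, and let $L$ be large. There is a smooth solution $u$ on $[-t_0,0)\times\T^d$ that satisfies \eqref{match} and blows up at $t=0$ as in Theorem \ref{main}(2),(3). For fixed $L$, the data $u(-t_0)$ are bounded in $C^\infty$.
\end{proposition}

\begin{proof}
We rescale by $u\mapsto N^{-1/q}u(N^{-2}t,N^{-1}\cdot)$ and work on $[-N^{3/4},0)\times(\R/2\pi N\Z)^d$. The rescaled pump $\tilde U$ and all its space-time derivatives are $\lsm a$ pointwise. Its residual is $\lsm a^{2q+1}N^{d/2}\le a$ in each $H^j$. Let
\[
\tilde W(t,x,y)=\chi(x/N)W(t,\theta^{-1/2}x).
\]
By \eqref{adm} and \eqref{scat}, its residual is $O((\min(1,|t|)/N)^\infty)$ in each $H^j$.

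Fix $R'$ such that $\tilde W=O(|t|^\infty)$ for $|x|\geq R'/2$. Let $Z$ be the solution with $Z(0)=(1-\chi(x/R'))\tilde U(0)$. On $[-1,0]$, energy estimates give $\|Z-\tilde U\|_{H^j}\lsm a$. So all space-time derivatives of $Z$ are $\lsm a$, and they vanish at $t=0$ for $|x|<R'$. The residual of $\tilde W+Z$ is therefore $\lsm a|t|^j$ in $H^j$, with a power of $M$ that does not depend on $j$. Lemma \ref{glue} with $\Lambda=1$ gives a solution
\[
u=\tilde W+Z+O(|t|^\infty)\quad\text{on }[-1,0),\qquad\|u-\tilde W-\tilde U\|_{H^j}\lsm a .
\]
By \eqref{adm}, $\|u(t)\|_{L^\infty}\approx|t|^{-\gamma}$ as $t\uparrow0$, and the mean of $u(t,0,y)$ over $y$ tends to infinity in modulus. As $s_{q,d}>m/2$, the Sobolev inequality in $x$ shows that $\|u(t)\|_{H^{s_{q,d}}}\to\infty$.

On $[-N^{3/4},-1]$, the residual of $\tilde W+\tilde U$ is $\lsm a$ in $L^1_tH^j$, and $\int\|\tilde W+\tilde U\|_{W^{j,\infty}}^{2q}dt\lesssim1$. By Gronwall's lemma, $u$ extends to this interval with $\|u-\tilde W-\tilde U\|_{H^j}\lsm a$. At $t=-N^{3/4}$, \eqref{scat} allows us to replace $\tilde W$ by the periodized free wave, with an error $\lsm N^{-3qm/4}\le a$. Scaling back, the left side of \eqref{match} is $\lsm aM^{-d/2}=M^{-13d/16}$.
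\end{proof}

\subsection{Conclusion and genericity}
\begin{proof}[Proof of Theorem \ref{main}]
By the Borel--Cantelli lemma, we can fix $Q\in\mathcal B$ for which Proposition \ref{long} holds for all large $L$. We extend the solution of Proposition \ref{short} back to $-T$ and translate time. This gives a smooth solution that blows up as in (2) and (3), with
\begin{equation}\label{final}
\|u_0\|_{H^{3d/5}}<M^{-d/100},\qquad T_*=T\le M^{2qd/3}.
\end{equation}

For fixed $L$, the same is true for all positive definite forms close to $Q$, whether or not they belong to $\mathcal Q$. Indeed, let $Q_n\to Q$, and let $u_n$ be the corresponding solutions of Proposition \ref{short}. Along a subsequence, $u_n(-t_0)$ converges in $C^\infty$ to a datum satisfying \eqref{match} for $Q$. Proposition \ref{long} applies to this datum. The flow on the fixed interval $[-T,-t_0]$ is continuous with respect to the datum and the metric. So $u_n$ satisfies \eqref{final} for large $n$ in the subsequence, which proves the claim.

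Now let $B$ be an integer matrix with nonzero determinant, and let $c>0$. If $u$ is a solution for a form $Q'$, then $c^\gamma u(ct,B\,\cdot)$ is a solution for the form $n\mapsto cQ'((B^{\mathsf T})^{-1}n)$. Norms and times change by factors independent of $L$. Given $\eps>0$, we take $L$ large in \eqref{final}. Since $\frac{70}{100}>\frac23$, properties (1)--(4) then hold in a neighborhood of $cQ\circ(B^{\mathsf T})^{-1}$.

These forms are dense among the positive definite ones. Hence, for each $\eps$, the conclusion holds on a dense open set of flat metrics. It remains to intersect these sets over $\eps=1,\frac12,\frac13,\dots$
\end{proof}

\begin{thebibliography}{99}
\bibitem{BFM} D. Bambusi, R. Feola, and R. Montalto. Almost global existence for some Hamiltonian PDEs with small Cauchy data on general tori. arXiv:2208.00413.
\bibitem{BC} J. Bernier and N. Camps. Long time stability for cubic nonlinear Schr\"odinger equations on non-rectangular flat tori. arXiv:2402.04122.
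\bibitem{Bo93} J. Bourgain. Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations I. \emph{Geom. Funct. Anal.}, 3, 1993.
\bibitem{Bo99} J. Bourgain. Growth of Sobolev norms in linear Schr\"odinger equations with quasi-periodic potential. \emph{Comm. Math. Phys.}, 204, 1999.
\bibitem{Bo00} J. Bourgain. Problems in Hamiltonian PDE's. \emph{Geom. Funct. Anal.}, Special Volume, 2000.
\bibitem{BD} J. Bourgain and C. Demeter. The proof of the $l^2$ decoupling conjecture. \emph{Ann. of Math.}, 182, 2015.
\bibitem{BW} J. Bourgain and W. Wang. Construction of blowup solutions for the nonlinear Schr\"odinger equation with critical nonlinearity. \emph{Ann. Scuola Norm. Sup. Pisa}, 25, 1997.
\bibitem{BCGS} K. Buck, A. Carballeira, J. G\'omez-Serrano, and J. Shi. Blow-up for energy supercritical defocusing nonlinear Schr\"odinger equations in dimensions three, four and five. arXiv:2609.23685.
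\bibitem{BGT} N. Burq, P. G\'erard, and N. Tzvetkov. Strichartz inequalities and the nonlinear Schr\"odinger equation on compact manifolds. \emph{Amer. J. Math.}, 126, 2004.
\bibitem{CGSS} G. Cao-Labora, J. G\'omez-Serrano, J. Shi, and G. Staffilani. Non-radial implosion for the defocusing nonlinear Schr\"odinger equation in $\T^d$ and $\R^d$. arXiv:2410.04532.
\bibitem{CDS} R. Carles, E. Dumas, and C. Sparber. Multiphase weakly nonlinear geometric optics for Schr\"odinger equations. \emph{SIAM J. Math. Anal.}, 42, 2010.
\bibitem{CW90} T. Cazenave and F. B. Weissler. The Cauchy problem for the critical nonlinear Schr\"odinger equation in $H^s$. \emph{Nonlinear Anal.}, 14, 1990.
\bibitem{CW92} T. Cazenave and F. B. Weissler. Rapidly decaying solutions of the nonlinear Schr\"odinger equation. \emph{Comm. Math. Phys.}, 147, 1992.
\bibitem{Ch} X. Chen. Infinite cascades for the defocusing cubic nonlinear Schr\"odinger equation on the square torus. arXiv:2611.24906.
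\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka, and T. Tao. Transfer of energy to high frequencies in the cubic defocusing nonlinear Schr\"odinger equation. \emph{Invent. Math.}, 181, 2010.
\bibitem{DGG} Y. Deng, P. Germain, and L. Guth. Strichartz estimates for the Schr\"odinger equation on irrational tori. \emph{J. Funct. Anal.}, 273, 2017.
\bibitem{GHP} M. Guardia, E. Haus, and M. Procesi. Growth of Sobolev norms for the analytic NLS on $\T^2$. \emph{Adv. Math.}, 301, 2016.
\bibitem{GLS} S. Gueye, F. G. Longmou-Moffo, and M. Sy. Probabilistic global-wellposedness for the energy-supercritical Schr\"odinger equations on compact manifolds. arXiv:2502.08812.
\bibitem{IP} A. D. Ionescu and B. Pausader. The energy-critical defocusing NLS on $\T^3$. \emph{Duke Math. J.}, 161, 2012.
\bibitem{Me} F. Merle. Construction of solutions with exactly $k$ blow-up points for the Schr\"odinger equation with critical nonlinearity. \emph{Comm. Math. Phys.}, 129, 1990.
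\bibitem{MRRS} F. Merle, P. Rapha\"el, I. Rodnianski, and J. Szeftel. On blow up for the energy super critical defocusing nonlinear Schr\"odinger equations. \emph{Invent. Math.}, 227, 2022.
\bibitem{OAI} OpenAI. Stable self-similar blowup for a supercritical defocusing Schr\"odinger equation on the torus. Preprint, \texttt{github.com/openai/math}, 2026.
\bibitem{PP} M. Procesi and C. Procesi. A normal form for the Schr\"odinger equation with analytic non-linearities. \emph{Comm. Math. Phys.}, 312, 2012.
\bibitem{SK} H. Segur and M. D. Kruskal. Nonexistence of small-amplitude breather solutions in $\phi^4$ theory. \emph{Phys. Rev. Lett.}, 58, 1987.
\bibitem{Sy} M. Sy. Almost sure global well-posedness for the energy supercritical Schr\"odinger equations. \emph{J. Math. Pures Appl.}, 154, 2021.
\bibitem{Wa10} W.-M. Wang. Supercritical nonlinear Schr\"odinger equations II: almost global existence. arXiv:1007.0154.
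\bibitem{Wa16} W.-M. Wang. Energy supercritical nonlinear Schr\"odinger equations: quasiperiodic solutions. \emph{Duke Math. J.}, 165, 2016.
\end{thebibliography}
\end{document}
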